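\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\D}{\mathbb D}
\newcommand{\CP}{\mathbb P}
\newcommand{\X}{\mathcal X}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\res}{\operatorname{res}}
\newcommand{\pr}{\operatorname{pr}}

\title{Cohomological decompositions of the diagonal\\ of Fano double covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $n\geq 4$ and $d\geq n-1$. We prove that a double cover of $\CP^n_\C$ branched along a very general hypersurface of degree $2d$ has no integral cohomological decomposition of the diagonal. For sextic and octic double fourfolds this answers a question of Voisin. The same conclusion holds for very general complete intersections of dimension at least three and index at most two that are not intersections of quadrics. The proof specializes integral correspondences from the general fibre of a semi-stable degeneration to the double locus of its special fibre.
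\end{abstract}

\section{Introduction}

A smooth complex projective variety $X$ of dimension $n$ has a \emph{cohomological decomposition of the diagonal} if
\begin{equation}\label{eq:dec}
[\Delta_X]=[X\times x]+[\Gamma]\in H^{2n}(X\times X,\Z)
\end{equation}
for a point $x\in X$ and an integral $n$-cycle $\Gamma$ that does not dominate the first factor. Stably rational varieties satisfy (\ref{eq:dec}) even modulo rational equivalence. The specialization method of \cite{Voi15,CTP16} has excluded this stronger, Chow-theoretic decomposition for many Fano varieties. These include cyclic covers \cite{HPT,Oka}, complete intersections \cite{CL} and, most recently, very general hypersurfaces of degree at least four in every dimension \cite{Hot,BBPZ}.

Those results do not exclude (\ref{eq:dec}): Ottem \cite{Ott} has shown that the two notions differ already for rationally connected threefolds. In dimension three, (\ref{eq:dec}) is known to fail for very general quartic and sextic double solids \cite{Voi15,Bea}, for very general quartic threefolds \cite[Section 2]{Voi26} and, by work of Engel, de Gaay Fortman and Schreieder \cite{EGFS}, for very general cubic threefolds. In higher dimensions the known degenerations pass to positive characteristic or have singularities worse than nodes, and they give no direct control over (\ref{eq:dec}). Voisin \cite[Section 2]{Voi26} raises the problem for five families of fourfolds, namely quartics, quintics, and the quartic, sextic and octic double covers of $\CP^4$. Our main result concerns double covers.

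\begin{theorem}\label{thm:double}
Let $n\geq 4$ and $d\geq n-1$ be integers, and let $X\to\CP^n_\C$ be the double cover branched along a very general hypersurface of degree $2d$.

Then $X$ has no cohomological decomposition of the diagonal.
\end{theorem}

The variety $X$ is Fano if $d\leq n$, and its index is then $n+1-d$. So the theorem covers the Fano double covers of index one and two. For $n=4$ it reads as follows.

\begin{corollary}\label{cor:fourfolds}
Very general sextic and octic double covers of $\CP^4_\C$ have no cohomological decomposition of the diagonal.
\end{corollary}

We obtain Theorem \ref{thm:double} from a statement about arbitrary semi-stable degenerations with two components, Theorem \ref{thm:descent} below. The same statement applies to complete intersections of any codimension.

\begin{theorem}\label{thm:ci}
Let $X\subset\CP^{n+r}_\C$ be a very general complete intersection of dimension $n\geq3$ and multidegree $(d_1,\dots,d_r)$. Assume that $d_i\geq 3$ for some $i$ and that $\sum_i(d_i-1)\geq n-1$.

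Then $X$ has no cohomological decomposition of the diagonal.
\end{theorem}

For Fano varieties the inequality says that the index is at most two. In dimension four, the theorem applies to the multidegrees $(2,3)$, $(2,4)$, $(3,3)$ and $(2,2,3)$, and to the two families of hypersurfaces on Voisin's list. We do not settle the remaining family on that list, the quartic double fourfolds; see Section \ref{sec:questions}.

That the double locus of a degeneration can obstruct the stable rationality of the general fibre is an idea of Nicaise and Ottem \cite{NO22}, based on the motivic volume of \cite{NS}. Pavic and Schreieder \cite{PS} gave a counterpart for Chow-theoretic decompositions. The degenerations we use are the standard ones from that circle of ideas. What changes is the information that is specialized, because an identity in the cohomology of the general fibre does not determine the limit of a cycle up to rational equivalence.

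We specialize an intersection number instead. To each component of $\Gamma$ we attach an integral cycle on $Y\times Y$, where $Y$ is the double locus, and we prove a formula that compares the bilinear forms which the two cycles induce on cohomology. The new cycle is again non-dominant. The formula does not involve the degree of the base change needed to define $\Gamma$, so no integrality is lost. Repeating this step leads to a cubic threefold, where \cite{EGFS} gives a contradiction.

\section{Notations}

We work over $\C$, and cohomology has rational coefficients unless others are specified. A very general point of a variety is one that avoids a suitable countable union of proper closed subsets. Linear equations are allowed in the multidegree of a complete intersection.

Let $X$ be a smooth projective variety of dimension $n$. A \emph{correspondence} on $X$ is an $n$-cycle $\Gamma$ on $X\times X$ with integral coefficients. It is \emph{non-dominant} if none of its components dominates the first factor. For $u,v\in H^n(X)$ we put
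$$
\langle u,v\rangle_\Gamma:=\int_\Gamma \pr_2^\ast u\cup\pr_1^\ast v
\qquad\text{and}\qquad
\langle u,v\rangle_X:=\int_X u\cup v .
$$

\begin{definition}
A subspace $V\subset H^n(X)$ is \emph{negligible} if there is a non-dominant correspondence $\Gamma$ on $X$ with $\langle u,v\rangle_\Gamma=\langle u,v\rangle_X$ for all $u,v\in V$.
\end{definition}

If $n\geq1$ and (\ref{eq:dec}) holds, then every subspace of $H^n(X)$ is negligible, since $\pr_2^\ast u$ vanishes on $X\times x$.

Suppose that $X$ is a complete intersection or a double cover of $\CP^n$, and let $h$ be the pullback of the hyperplane class. By the Lefschetz theorem, the cohomology of $X$ outside the middle degree is spanned by powers of $h$. We write
$$
P(X):=\ker\big(h\cup-:H^n(X)\to H^{n+2}(X)\big)
$$
for the primitive cohomology. Thus $H^n(X)=P(X)$ for odd $n$, and $H^n(X)=P(X)\oplus\Q h^{n/2}$ for even $n$.

The following is the usual spreading argument, cf.\ \cite[Section 2]{Voi15}.

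\begin{lemma}\label{lem:spread}
Let $\pi:\X\to B$ be a smooth projective family of $n$-dimensional varieties over a smooth quasi-projective variety, and let $V\subset R^n\pi_\ast\Q$ be a local subsystem.
\begin{enumerate}
\item The set of $b\in B$ for which $V_b$ is negligible is a countable union of closed subsets.
\item Assume that $B$ is a curve and that every $V_b$ is negligible. Then there are a finite cover $B'\to B$, integers $m_i$, and finitely many subvarieties $T_i\subset \X\times_B\X\times_BB'$ of dimension $n+1$ with the following properties. Each $T_i$ dominates $B'$, none dominates the first factor $\X$, and for all but finitely many $s\in B'$ the cycle $\sum_i m_i[(T_i)_s]$ induces the intersection form on $V_s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider triples $(D,\Gamma^+,\Gamma^-)$, where $D$ is an effective divisor on a fibre $X_b$ and $\Gamma^\pm$ are effective $n$-cycles supported on $D\times X_b$. By the theory of relative Chow varieties, they are parametrized by countably many varieties that are projective over $B$. On each of these the class of $\Gamma^+-\Gamma^-$ is locally constant. Hence it induces the intersection form on $V$ either at all points or at none. This proves the first assertion.

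In the situation of the second assertion, one of the parameter spaces on which the forms agree dominates $B$. Let $B'$ be the normalization of a curve in it that is finite over $B$, and let $\sum m_i[T_i]$ be the closure of the cycle $\Gamma^+-\Gamma^-$ at the generic point of $B'$.
\end{proof}

The only non-existence result that we take from the literature is that a very general cubic threefold has no cohomological decomposition of the diagonal. Indeed, such a decomposition makes the minimal curve class of the intermediate Jacobian algebraic \cite{Voi17}, and this class is not algebraic by \cite{EGFS}. We use the result in the following form; the reduction is taken from \cite[Section 3]{Voi26}.

\begin{lemma}\label{lem:cubic}
If $X$ is a very general cubic threefold, then $H^3(X)$ is not negligible.
\end{lemma}

\begin{proof}
Suppose that a non-dominant correspondence $\Gamma$ induces the intersection form on $H^3(X)$. The integral cohomology of $X$ is torsion-free, so the K\"unneth component of $[\Delta_X]-[\Gamma]$ in $H^3(X,\Z)\otimes H^3(X,\Z)$ vanishes. The even integral cohomology of $X$ is generated by $X$, a hyperplane section $H$, a line $\ell$ and a point $x$. Therefore
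$$
[\Delta_X]-[\Gamma]=c_0[X\times x]+c_1[H\times\ell]+c_2[\ell\times H]+c_3[x\times X]
$$
with $c_i\in\Z$. Pushing forward to the first factor gives $c_0=1$. This is a cohomological decomposition of the diagonal, a contradiction.
\end{proof}

\section{Intersection numbers in semi-stable families}

Let $\D$ be the unit disc. A proper holomorphic map $\ZZ\to\D$ from a complex manifold of dimension $n+1$ is \emph{strictly semi-stable} if it is a submersion over $\D\setminus\{0\}$ and its special fibre $Z_0=\sum_aZ_a$ is a reduced simple normal crossing divisor.

The real oriented blow-up of $\ZZ$ along all the $Z_a$ maps to the real oriented blow-up $[0,1)\times S^1$ of $\D$. This map is a topological fibre bundle, see \cite{Usui} and \cite[Theorem 5.1]{NaOg}. We denote its fibre over $(0,1)$ by $Z_\infty$, and the natural projection by
$$
\tau:Z_\infty\to Z_0 .
$$
If $\ZZ\to\D$ is locally given by $s=z_0\cdots z_m$, then $Z_\infty$ is given in polar coordinates by $\prod|z_i|=0$ and $\sum\arg z_i=0$. So the fibre of $\tau$ over a point that lies on exactly $m+1$ components is an $m$-dimensional torus. Transport along the positive real axis identifies $Z_\infty$ with the fibre $Z_s$, for $0<s<1$, as an oriented topological manifold.

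Let $f:\ZZ\to\X$ be a holomorphic map of strictly semi-stable families which covers $s\mapsto s^e$. A local equation of a component of $X_0$ pulls back to a unit times a monomial in the $z_i$. Hence $f$ lifts to the real oriented blow-ups and induces a map $f:Z_\infty\to X_\infty$. This map commutes with the projections $\tau$, and on cohomology it corresponds to $f:Z_s\to X_{s^e}$.

\subsection{Residues along the double locus}

For the rest of this section, $\X\to\D$ is strictly semi-stable of relative dimension $n\geq 2$. We assume that its special fibre $X_0=X_1\cup X_2$ is projective with two components, and that $Y:=X_1\cap X_2$ is connected.

Put $X_i^+:=\tau^{-1}(X_i)$ and $N:=\tau^{-1}(Y)$. Then $X_i^+$ is a compact manifold with interior $X_i\setminus Y$ and boundary $N$, and $N\to Y$ is a circle bundle. We orient $N$ as the boundary of $X_1^+$, which also orients the circles. Restriction to $N$ followed by integration over the circles gives a map
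$$
\res:H^n(X_\infty)\to H^{n-1}(Y),
$$
whose sign is fixed by $\int_Nu\cup\tau^\ast v=\langle\res u,v\rangle_Y$. It vanishes on $\tau^\ast H^n(X_0)$.

When a closed oriented $2n$-manifold is the union of two pieces $A$ and $B$ that meet along their common boundary, we choose the sign of the Mayer--Vietoris map $\partial:H^{n-1}(A\cap B)\to H^n(A\cup B)$ so that
\begin{equation}\label{eq:MV}
\int_{A\cup B}u\cup\partial\eta=\int_{\partial A}u\cup\eta
\end{equation}
for all $u$ of degree $n$. Applying this to $X_\infty=X_1^+\cup X_2^+$, we define
$$
\delta:H^{n-1}(Y)\to H^n(X_\infty),\qquad \delta(v):=\partial(\tau^\ast v).
$$
By construction,
\begin{equation}\label{eq:adjoint}
\langle u,\delta(v)\rangle_{X_\infty}=\langle\res u,v\rangle_Y .
\end{equation}

\begin{lemma}\label{lem:res}
Assume that $H^n(X_1)\to H^n(Y)$ is surjective. Let $v\in H^{n-1}(Y)$ be orthogonal to the images of $H^{n-1}(X_1)$ and $H^{n-1}(X_2)$. Then $v$ lies in the image of $\res$.
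\end{lemma}

\begin{proof}
By Poincar\'e duality, the image of $v$ in $H^{n+1}(X_i)$ is zero. The exact sequence
$$
H^n(X_i\setminus Y)\to H^{n-1}(Y)\to H^{n+1}(X_i)
$$
thus provides classes $u_i\in H^n(X_i^+)$ whose restrictions to $N$ both have fibre integral $v$. By the Gysin sequence of the circle bundle, $u_1|_N-u_2|_N=\tau^\ast w$ for some $w\in H^n(Y)$. Extend $w$ to $X_1$ and subtract its pullback from $u_1$. The two classes then agree on $N$, so they come from a class $u\in H^n(X_\infty)$, and $\res u=v$.
\end{proof}

\subsection{Two limit formulas}

Let $\ZZ\to\D$ be a second strictly semi-stable family of relative dimension $n$, whose special fibre may have any number of components. Let
$$
f,g:\ZZ\to\X
$$
be two holomorphic maps which cover $s\mapsto s^e$. Define integers $\rho(a)$ and $\sigma(a)$ by
$$
f^\ast X_2=\sum_a\rho(a)Z_a\qquad\text{and}\qquad g^\ast X_2=\sum_a\sigma(a)Z_a .
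$$
Since $f^\ast X_1+f^\ast X_2=eZ_0$, we have $0\leq\rho(a)\leq e$ and
\begin{equation}\label{eq:where}
f(Z_a)\subset X_2\iff\rho(a)>0,\qquad f(Z_a)\subset X_1\iff\rho(a)<e .
\end{equation}
The same holds for $g$ and $\sigma$.

A \emph{wall} is a connected component $W$ of an intersection $Z_a\cap Z_b$ with $\rho(a)=0$ and $\rho(b)>0$. It is a compact complex manifold of dimension $n-1$, and $f(W)\subset Y$. Its \emph{weight} is
$$
c_W:=\sigma(b)-\sigma(a).
$$
If $c_W\neq0$, then one of $\sigma(a),\sigma(b)$ is positive and the other is less than $e$, so $g(W)\subset Y$ by (\ref{eq:where}). We can therefore define correspondences on $X_1$ and on $Y$ by
\begin{equation}\label{eq:cycles}
\Gamma_1(f,g):=\sum_{\rho(a)=\sigma(a)=0}(f,g)_\ast[Z_a]
\qquad\text{and}\qquad
\Gamma_Y(f,g):=\sum_{W}c_W\,(f,g)_\ast[W],
\end{equation}
where $W$ runs through the walls of non-zero weight.

\begin{lemma}\label{lem:component}
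Let $u,v\in H^n(X_0)$ be classes that vanish on $X_2$. Then
$$
\int_{Z_\infty}g^\ast\tau^\ast u\cup f^\ast\tau^\ast v=\big\langle u|_{X_1},v|_{X_1}\big\rangle_{\Gamma_1(f,g)} .
$$
\end{lemma}

\begin{proof}
We have $\tau_\ast[Z_\infty]=\sum_a[Z_a]$, so the left hand side equals $\sum_a\int_{Z_a}g^\ast u\cup f^\ast v$. By (\ref{eq:where}), a summand vanishes unless $\rho(a)=\sigma(a)=0$.
\end{proof}

The second formula involves a class that need not come from the special fibre.

\begin{proposition}\label{prop:wall}
For all $u\in H^n(X_\infty)$ and $v\in H^{n-1}(Y)$, we have
$$
\int_{Z_\infty}g^\ast u\cup f^\ast\delta(v)=\langle\res u,v\rangle_{\Gamma_Y(f,g)} .
$$
\end{proposition}

\begin{proof}
We first reduce to an integral over the preimage of the walls. Put
$$
A:=\tau^{-1}\Big(\bigcup_{\rho(a)=0}Z_a\Big),\qquad B:=\tau^{-1}\Big(\bigcup_{\rho(b)>0}Z_b\Big),\qquad M:=A\cap B .
$$
These are compact semi-analytic sets, so they are subcomplexes of a triangulation of $Z_\infty=A\cup B$. We have $M=\tau^{-1}(M_0)$, where $M_0\subset Z_0$ is the union of the walls, and $M$ carries the fundamental cycle $\partial A$. By (\ref{eq:where}), $f(A)\subset X_1^+$ and $f(B)\subset X_2^+$. The naturality of the Mayer--Vietoris sequence and (\ref{eq:MV}) give
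\begin{equation}\label{eq:M}
\int_{Z_\infty}g^\ast u\cup f^\ast\delta(v)=\int_Mg^\ast u\cup\tau^\ast f^\ast v ,
\end{equation}
where $f^\ast v\in H^{n-1}(M_0)$ is the pullback along $f:M_0\to Y$.

We evaluate the right hand side with the Leray spectral sequence
$$
E_2^{p,q}=H^p(M_0,R^q\tau_\ast\Q)\Rightarrow H^{p+q}(M),
$$
whose filtration we denote by $F^\bullet$. Let $U\subset M_0$ be the open set of points that lie on exactly two components of $Z_0$. It is the disjoint union of the connected sets $W\cap U$, and $\tau$ is an oriented circle bundle over it. The complement $M_0\setminus U$ has real dimension at most $2n-4$. Hence
\begin{equation}\label{eq:top}
E_2^{2n-2,1}=H^{2n-2}_c(U,R^1\tau_\ast\Q)=H_c^{2n-1}(\tau^{-1}(U))=\bigoplus_W\Q ,
\end{equation}
where the last identification is integration. Moreover, $E_2^{p,q}=0$ for $p>2n-2$. It follows that $F^{2n-1}H^{2n-1}(M)=0$ and that (\ref{eq:top}) surjects onto $F^{2n-2}H^{2n-1}(M)$ by extension by zero. So the integral over $M$ of a class in $F^{2n-2}H^{2n-1}(M)$ is the sum of the entries of any of its representatives in (\ref{eq:top}).

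For the map $\tau:X_\infty\to X_0$ we have $R^1\tau_\ast\Q=\Q_Y$ and $R^q\tau_\ast\Q=0$ for $q\geq2$. Thus $u$ lies in $F^{n-1}H^n(X_\infty)$, and it is represented by $\res u\in H^{n-1}(X_0,\Q_Y)$. The map $g:M\to X_\infty$ induces a morphism of Leray spectral sequences. On the row $q=1$ it is given by a morphism of sheaves
$$
\varphi:g^{-1}\Q_Y\to R^1\tau_\ast\Q
$$
on $M_0$. The spectral sequence of $M$ is a module over $H^\ast(M_0)$. Therefore the integrand in (\ref{eq:M}) lies in $F^{2n-2}H^{2n-1}(M)$, and it is represented by the image under $\varphi$ of
$$
g^\ast(\res u)\cup f^\ast v\in H^{2n-2}(M_0,g^{-1}\Q_Y).
$$

The entry of this representative at a wall $W\subset Z_a\cap Z_b$ is found by restricting to $W$. Suppose first that $g(W)\not\subset Y$. Then $c_W=0$. The restriction of $g^{-1}\Q_Y$ to $W$ is supported on a proper analytic subset, so it has no cohomology in degree $2n-2$, and the entry is zero as well.

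Suppose now that $g(W)\subset Y$. Then $g^{-1}\Q_Y$ restricts to $\Q_W$, and over $W\cap U$ the map $\varphi$ is multiplication by the degree of $g$ on the circles. Near a point of $W\cap U$, choose equations $z_a,z_b$ of $Z_a,Z_b$ with $s=z_az_b$, and let $y$ be a local equation of $X_2$. The circles of $M=\partial A$ are parametrized by $\arg z_b$, and those of $N=\partial X_1^+$ by $\arg y$. In both cases the parameter is the argument of a normal coordinate inside the piece whose boundary we take, so the two orientations are related to the parameters by the same sign. Up to a unit, $g^\ast y=z_a^{\sigma(a)}z_b^{\sigma(b)}$, and $\arg z_a=-\arg z_b$ on $Z_\infty$. The degree is thus $\sigma(b)-\sigma(a)=c_W$, and the entry at $W$ is
$$
c_W\int_Wg^\ast(\res u)\cup f^\ast v .
$$
Summing over the walls proves the proposition.
\end{proof}

\section{Negligible cohomology descends to the double locus}

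We now combine the two formulas with semi-stable reduction. Let $C$ be a smooth curve with a point $0$, and let $\pi:\X\to C$ be a projective morphism from a smooth variety. We assume that $\pi$ is smooth with connected fibres of dimension $n\geq2$ over $C\setminus\{0\}$. We also assume that $X_0=X_1\cup X_2$ is a reduced simple normal crossing divisor with two components, whose intersection $Y$ is connected. After choosing a local coordinate $t$ at $0$, we can use the notation of the previous section.

\begin{theorem}\label{thm:descent}
Let $V\subset R^n\pi_\ast\Q$ be a local subsystem over $C\setminus\{0\}$, and let $V_\infty\subset H^n(X_\infty)$ be the corresponding subspace. Assume that $V_t$ is negligible for very general $t$. Then there are non-dominant correspondences $\Gamma_Y$ on $Y$ and $\Gamma_1$ on $X_1$ with the following properties.
\begin{enumerate}
\item If $u\in V_\infty$ and $v\in H^{n-1}(Y)$ with $\delta(v)\in V_\infty$, then
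$$
\langle\res u,v\rangle_{\Gamma_Y}=\langle\res u,v\rangle_Y .
$$
\item If $u,v\in H^n(X_0)$ vanish on $X_2$ and $\tau^\ast u,\tau^\ast v\in V_\infty$, then
$$
\big\langle u|_{X_1},v|_{X_1}\big\rangle_{\Gamma_1}=\big\langle u|_{X_1},v|_{X_1}\big\rangle_{X_1}.
$$
\end{enumerate}
\end{theorem}

\begin{proof}
By the first part of Lemma \ref{lem:spread}, $V_t$ is negligible for every $t\neq0$. The second part gives a cover of $C\setminus\{0\}$, integers $m_i$ and varieties $T_i$. Extend the cover to a finite morphism $C'\to C$ of smooth curves, and choose a point $0'$ over $0$. Enlarging $C'$ and decomposing the $T_i$, we may assume that their generic fibres over $C'$ are geometrically integral.

We apply the semi-stable reduction theorem \cite{KKMS} to the closures of the $T_i$ in $\X\times_C\X\times_CC'$. After a further finite base change, each closure is the image of a projective birational morphism from a smooth variety $\ZZ_i$ whose fibre over $0'$ is a reduced simple normal crossing divisor. Let $f_i,g_i:\ZZ_i\to\X$ be the maps to the first and the second factor, and choose a local coordinate $s$ at $0'$ with $t=s^e$.

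For small $s>0$, the cycle $\sum_im_i(f_i,g_i)_\ast[(Z_i)_s]$ induces the intersection form on $V_{s^e}$. Transporting this identity along the real axis, we find
\begin{equation}\label{eq:limit}
\sum_im_i\int_{(Z_i)_\infty}g_i^\ast u\cup f_i^\ast u'=\langle u,u'\rangle_{X_\infty}\qquad\text{for all }u,u'\in V_\infty .
\end{equation}
In the notation of (\ref{eq:cycles}), put
$$
\Gamma_Y:=\sum_im_i\,\Gamma_Y(f_i,g_i)\qquad\text{and}\qquad\Gamma_1:=\sum_im_i\,\Gamma_1(f_i,g_i).
$$
Taking $u'=\delta(v)$ in (\ref{eq:limit}), the first property follows from Proposition \ref{prop:wall} and (\ref{eq:adjoint}). The second follows from (\ref{eq:limit}), Lemma \ref{lem:component} and the equality $\tau_\ast[X_\infty]=[X_1]+[X_2]$.

It remains to see that both correspondences are non-dominant. The image $f_i(\ZZ_i)$ is a proper subvariety of $\X$ that dominates $C$, so its fibre over $0$ has dimension at most $n-1$. Every component $Z_a$ of the fibre of $\ZZ_i$ over $0'$ thus satisfies
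$$
\dim f_i(Z_a)\leq n-1 .
$$
This shows that $\Gamma_1$ is non-dominant. Let $W\subset Z_a\cap Z_b$ be a wall, with $\rho(a)=0$. By (\ref{eq:where}), the irreducible variety $f_i(Z_a)$ is not contained in $X_2$. Since $f_i(W)\subset f_i(Z_a)\cap X_2$, we get $\dim f_i(W)\leq n-2<\dim Y$. Hence $\Gamma_Y$ is non-dominant as well.
\end{proof}

\section{Applications to double covers and complete intersections}

We apply Theorem \ref{thm:descent} to two kinds of pencils. In both, $Q$ is a smooth variety of dimension $n+1$, and
$$
\X':=\{xy=tF\}\subset Q\times\A^1
$$
for sections $x$, $y$ and $F$ of line bundles on $Q$.
\begin{enumerate}
\item[(a)] Let $(d_1,\dots,d_r)$ be a multidegree with $d_1\geq2$. Let $Q\subset\CP^{n+r}$ be a general complete intersection of multidegree $(d_2,\dots,d_r)$, and let $x$, $y$ and $F$ be general forms of degrees $d_1-1$, $1$ and $d_1$. The general fibre of $\X'$ is a smooth complete intersection of multidegree $(d_1,\dots,d_r)$.
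\item[(b)] Let $Q$ be the total space of $\mathcal O_{\CP^n}(d)$, with tautological section $w$. Let $G$ and $F$ be general forms of degrees $d$ and $2d$ on $\CP^n$, and put $x=w-G$ and $y=w+G$. The general fibre of $\X'$ is the smooth double cover $w^2=G^2+tF$.
\end{enumerate}
In both cases $\X'$ is projective over $\A^1$. The varieties
$$
\{x=0\},\qquad\{y=0\},\qquad Y:=\{x=y=0\},\qquad S:=\{x=y=F=0\}
$$
are smooth complete intersections in projective space, of dimensions $n$, $n$, $n-1$ and $n-2$. In case (a), $Y$ has multidegree $(d_1-1,d_2,\dots,d_r,1)$. In case (b), the first two are copies of $\CP^n$, and $Y$ is the hypersurface $\{G=0\}\subset\CP^n$.

Let $\X\to\X'$ be the blow-up of the Weil divisor $\{y=t=0\}$. Away from $S\times\{0\}$ it is an isomorphism, and there $\X'$ is strictly semi-stable near $t=0$. At a point of $S$, the functions $x,y,F$ are part of a coordinate system on $Q$. In the chart $t=y\xi$ of the blow-up we have $x=\xi F$, so that $y,\xi,F$ are part of a coordinate system. In the chart $y=t\zeta$ we have $F=x\zeta$, so that $x,\zeta,t$ are part of a coordinate system.

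Hence, over a neighbourhood $C$ of $0\in\A^1$, the family $\X$ satisfies the assumptions of the previous section. Its component $X_1$ is $\{x=0\}$, its component $X_2$ is the blow-up of $\{y=0\}$ along $S$, and $X_1\cap X_2=Y$. The hyperplane class defines a class $h\in H^2(\X)$.

\begin{proposition}\label{prop:step}
Assume that $P(X_t)$ is negligible for very general $t$.
\begin{enumerate}
\item If $n\geq4$, then $P(Y)$ is negligible.
\item If $n=3$, then $P(X_1)$ is negligible.
\end{enumerate}
\end{proposition}

\begin{proof}
We apply Theorem \ref{thm:descent} with $V_t=P(X_t)$. Then $V_\infty$ is the kernel of the cup product with $h$ on $H^n(X_\infty)$.

Let $n\geq4$ and $v\in P(Y)$. By the first part of the theorem, it suffices to show that $\delta(v)\in V_\infty$ and that $v\in\res(V_\infty)$. The first statement holds because $h\cup\delta(v)=\pm\partial\tau^\ast(h\cup v)=0$.

For the second we use Lemma \ref{lem:res}. The group $H^n(Y)$ is zero or spanned by a power of $h$, so $H^n(X_1)$ surjects onto it. The groups $H^{n-1}(X_1)$, $H^{n-1}(\{y=0\})$ and $H^{n-3}(S)$ are also zero or spanned by a power of $h$. The blow-up formula gives
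$$
H^{n-1}(X_2)=H^{n-1}(\{y=0\})\oplus H^{n-3}(S).
$$
The exceptional divisor meets $Y$ transversely in $S$, so the second summand maps to $H^{n-1}(Y)$ by the Gysin map of $S\subset Y$. As the class of $S$ in $Y$ is a multiple of $h$, the images of $H^{n-1}(X_1)$ and $H^{n-1}(X_2)$ lie in $h\cup H^{n-3}(Y)$. They are therefore orthogonal to $v$, and $v=\res u$ for some $u\in H^n(X_\infty)$. If $n$ is odd, then $u\in V_\infty$. If $n$ is even, we achieve this by adding a multiple of $h^{n/2}$, whose residue is zero.

Now let $n=3$. Then $V_\infty=H^3(X_\infty)$ and $H^3(Y)=0$. By the Mayer--Vietoris sequence, every class in $H^3(X_1)$ extends to a class on $X_0$ that vanishes on $X_2$. The second part of the theorem shows that $H^3(X_1)$ is negligible.
\end{proof}

Theorems \ref{thm:double} and \ref{thm:ci} are contained in the following statement.

\begin{theorem}\label{thm:precise}
Let $X$ be a very general complete intersection as in Theorem \ref{thm:ci}, or a very general double cover as in Theorem \ref{thm:double}. Then $P(X)$ is not negligible.
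\end{theorem}

\begin{proof}
If the assertion fails for one of these families, then by Lemma \ref{lem:spread} the primitive cohomology of every smooth member of that family is negligible. In particular, Proposition \ref{prop:step} then applies to each of the corresponding pencils (a) or (b).

We first treat complete intersections, by induction on $k:=\sum_i(d_i-1)$. If $k=2$, then the assumptions force $X$ to be a cubic threefold, and Lemma \ref{lem:cubic} applies.

Let $k\geq3$. We can order the degrees so that $d_1\geq2$ and $(d_1-1,d_2,\dots,d_r)$ still has an entry that is at least three. Indeed, if some degree is at least four, we put it first. Otherwise one degree equals three, and since $k\geq3$ another one is at least two; we put the latter first. Suppose that the assertion fails, and choose the data in (a) very general.

If $n\geq4$, then $Y$ is a very general complete intersection of dimension $n-1\geq3$ and multidegree $(d_1-1,d_2,\dots,d_r,1)$. Since $k-1\geq n-2$, the induction hypothesis shows that $P(Y)$ is not negligible. If $n=3$, then $X_1$ is a very general threefold of multidegree $(d_1-1,d_2,\dots,d_r)$. Since $k-1\geq2$, the induction hypothesis shows that $P(X_1)$ is not negligible. Both conclusions contradict Proposition \ref{prop:step}.

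Finally, suppose that the assertion fails for double covers with $n\geq4$ and $d\geq n-1$. Choose $G$ in (b) very general. By Proposition \ref{prop:step}, $P(Y)$ is negligible. But $Y$ is a very general hypersurface of dimension $n-1\geq3$ and degree $d\geq3$, with $d-1\geq\dim Y-1$. This contradicts the case already proved.
\end{proof}

\section{Questions}\label{sec:questions}

For quartic double fourfolds, the double locus of the pencil (b) is a quadric threefold, so our argument gives nothing. The very general member has no Chow-theoretic decomposition of the diagonal by \cite{HPT}.

\begin{question}[Voisin]
Does a very general quartic double cover of $\CP^4$ have a cohomological decomposition of the diagonal?
\end{question}

Passing from the general fibre of (a) or (b) to the double locus preserves the index. This is why the cubic threefold leads only to varieties of index at most two.

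\begin{question}
For which $n\geq5$ does a very general sextic double cover of $\CP^n$ have a cohomological decomposition of the diagonal?
\end{question}

\end{document}
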